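\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\So}{\Sigma^\circ}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\I}{i}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Unique ergodicity along transverse curves]{Unique ergodicity along curves transverse to Thurston's contact structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, on any curve of measured laminations that is transverse to the contact structure defined by Thurston's symplectic form, almost every minimal lamination is uniquely ergodic. Thus a rectifiable curve of minimal non-uniquely ergodic laminations is Legendrian, as a segment in a simplex of measures is. This extends the theorem of Kerckhoff, Masur and Smillie, and replaces the positivity hypothesis of Minsky and Weiss by the non-vanishing of one explicit quantity. As an application we answer Mahler's question for interval exchanges for every irreducible permutation: for almost every $s>0$, the exchange with lengths $(s,s^2,\ldots,s^d)$ is uniquely ergodic. The results also hold for absolutely friendly fractal measures.
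\end{abstract}

\maketitle

\section{Introduction}

In this paper, we study the curves in the space of measured laminations along which unique ergodicity fails for a set of parameters of positive measure. It can fail along a whole segment. Leininger, Lenzhen and Rafi \cite{LLR} construct a minimal filling lamination on the five-times punctured sphere whose projective measures form an interval. They show that the Teichm\"uller ray in the direction of any one of these measures accumulates on the whole interval. In contrast, by a theorem of Kerckhoff, Masur and Smillie \cite{KMS}, almost every point on the circle of directions of a quadratic differential is uniquely ergodic. Thurston's symplectic form vanishes on the first family and not on the second. We prove that this non-vanishing alone forces the second behavior.

Let $S$ be a surface of genus $g$ with $p$ punctures and set $\xi(S)=3g-3+p$. For a train track $\tau$ on $S$, let $V(\tau)$ be the cone of measured laminations carried by $\tau$, and let $\omega$ be the Thurston form on the weights. Every measured lamination is a finite sum of mutually singular ergodic measures, which we call its \emph{ergodic components}.

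\begin{theorem}\label{Thm:main}
Let $s\mapsto\lambda_s$ be a map from an interval to $V(\tau)$ that is differentiable almost everywhere. For almost every $s$, if $\nu$ is an ergodic component of $\lambda_s$ and $\omega(\nu,\dot\lambda_s)\neq0$, then the support of $\nu$ is uniquely ergodic. In particular, $\lambda_s$ is uniquely ergodic for almost every $s$ such that $\lambda_s$ is minimal and
\[
\omega(\lambda_s,\dot\lambda_s)\neq0 .
\]
\end{theorem}

The equation $\omega(\lambda,\dot\lambda)=0$ defines a contact structure in the charts of $\mathcal{PML}(S)$, and curves that satisfy it are called \emph{Legendrian}. By Masur \cite{Masur:TB}, a Teichm\"uller ray with filling and uniquely ergodic vertical lamination converges in the Thurston boundary. So, on a curve transverse to the contact structure, the limit set is a single point for almost every filling lamination. For families with enough parameters no transversality needs to be assumed.

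\begin{corollary}\label{Cor:manifold}
Let $\tau$ be a complete train track. On any $C^2$ submanifold of the projectivization of $V(\tau)$ of dimension at least $\xi(S)$, almost every filling lamination is uniquely ergodic.
\end{corollary}

The bound is sharp, since there are minimal filling laminations whose simplex of measures has dimension $\xi(S)-1$ \cite{Gabai,BLMR}.

The criterion is easy to check for interval exchanges. Let $\pi$ be an irreducible permutation of $d\geq2$ letters, and let $T_{\pi,a}$ be the exchange with lengths $a\in\RR_+^d$. The role of $\omega$ is played by
\[
Q_\pi(a,b)=\sum_{i<j,\ \pi(i)>\pi(j)}(a_ib_j-a_jb_i).
\]

\begin{theorem}\label{Thm:Mahler}
Let $a(s)$ be a real analytic curve in $\RR_+^d$, defined on an interval and contained in no rational hyperplane through the origin. If $Q_\pi(a,\dot a)$ is not identically zero, then $T_{\pi,a(s)}$ is uniquely ergodic for almost every $s$. In particular, for every irreducible $\pi$ and almost every $s>0$, the exchange with lengths $(s,s^2,\ldots,s^d)$ is uniquely ergodic.
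\end{theorem}

Our proof applies to absolutely friendly measures (see Section~\ref{Sec:friendly}) in place of Lebesgue measure. This class includes, for example, products of middle-thirds Cantor measures. In the full parameter space transversality is automatic, and we obtain the following extension of the Masur--Veech theorem.

\begin{theorem}\label{Thm:fractal}
If $m$ is an absolutely friendly measure on $\RR^d$, then $T_{\pi,a}$ is uniquely ergodic for $m$--almost every $a\in\RR^d_+$.
\end{theorem}

Here is the idea of the proof. After flowing for time $t$, a change of parameter of size $e^{-2t}$ looks like a shear whose rate is constant on each ergodic component. The rates may have different signs. A short curve that visits several components then need not move with the parameter, and the argument of \cite{KMS} does not apply to it. We make no attempt to control such curves. We find one subsurface with short boundary on which the rate is non-zero, and wait until its boundary has grown to a definite length. The waiting time depends on the parameter and we have no bound for it. Nevertheless, for about half of the parameters the subsurface contains no short curve at that moment. It is then part of a larger subsurface with the same rate. After finitely many steps we reach the whole surface.

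Our results do not decide what happens on Legendrian curves. In particular, we do not know whether the hypothesis on $Q_\pi$ in Theorem~\ref{Thm:Mahler} can be dropped when the curve lies in no affine hyperplane.

\subsection*{History and related results}
Minimal non-uniquely ergodic interval exchanges have been known for a long time; see for example Keane \cite{Keane}. The limit sets of the corresponding Teichm\"uller rays are studied in \cite{LLR,CMW,BLMR}. Masur \cite{Masur:IET} and Veech \cite{Veech} proved that these exchanges have measure zero. For their Hausdorff dimension see \cite{MS,Masur:HD,CM}. The theorem of \cite{KMS} was extended to certain singular measures on the circle by Veech \cite{Veech:M}, and made quantitative by Minsky and Weiss \cite{MW:ND}.

Weiss \cite{Weiss} raised the question for submanifolds and fractal sets, in analogy with Mahler's problem in Diophantine approximation. The closest earlier work is that of Minsky and Weiss \cite{MW}. They treat lines and curves whose tangent vector is \emph{positive}. This requires it to pair with the same strict sign against every invariant measure of the exchange, and it makes the tangent line the projection of a horocycle. They deduce the last statement of Theorem~\ref{Thm:Mahler} for the permutation $\pi(i)=d+1-i$. Fr\k{a}czek \cite{Fraczek} has applied this approach to billiards. At a uniquely ergodic parameter without connections, transversality implies positivity up to sign. The new issue is to show that the parameters where the sign condition fails form a null set.

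Two of our tools are adapted from earlier work. Isolated short curves and the covering argument of Section~\ref{Sec:short} come from \cite{KMS,MW:ND}. The constancy of ergodic averages on a component of a limiting surface is the idea behind Masur's criterion \cite{Masur:HD}; see also \cite{McMullen}. Deformations that shear the ergodic components at different rates are the tremors of Chaika, Smillie and Weiss \cite{CSW}.

\subsection{Notation}
The ball in $\RR^k$ with center $s$ and radius $r$ is $B(s,r)$. If $J$ is a ball, $5J$ is the concentric ball with five times the radius. The symbols $o(\cdot)$ and $O(\cdot)$ refer to $n\to\infty$ unless another limit is indicated, and are uniform in the curves and parameters that occur.

\section{Background}

\subsection{Train tracks}\label{Sec:tracks}
We refer to \cite{PH}. Let $W(\tau)$ be the space of real weights on $\tau$ that satisfy the switch conditions, so that $V(\tau)\subset W(\tau)$. If $\tau$ is oriented, elements of $W(\tau)$ are $1$--cycles and $\omega$ is their intersection number. In general $\omega$ is half of the intersection number of the lifts to the orientation double cover. For a complete track, $\omega$ is non-degenerate and $W(\tau)$ has dimension $2\xi(S)$. If a recurrent track $\tau'$ is carried by $\tau$, the linear map $W(\tau')\to W(\tau)$ is injective and preserves $\omega$.

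\subsection{Translation surfaces}\label{Sec:translation}
Let $\Sigma$ be a closed oriented surface of positive genus, let $Z\subset\Sigma$ be finite and non-empty, and put $\So=\Sigma\setminus Z$ and $H^1=H^1(\Sigma,Z;\RR)$. Every translation structure on $\Sigma$ with singularities in $Z$ has a triangulation by saddle connections with vertex set $Z$ \cite{MS}. Given a triangulation, we identify a class in $H^1$ with its representative closed $1$--form that is constant on each triangle. Two classes $x,y$ with $x\wedge y>0$ on every triangle define a translation surface $M(x,y)$ with holomorphic form $x+iy$. We call $x$ its \emph{real period class}. The vertical measured foliation depends only on $x$ and the triangulation.

We say that $M(x,y)$ is \emph{recurrent} if the length of the shortest saddle connection of $M(e^tx,e^{-t}y)$ does not tend to zero as $t\to\infty$. This does not depend on $y$, because the identity map from $M(e^tx,e^{-t}y)$ to $M(e^tx,e^{-t}y')$ is uniformly bi-Lipschitz for $t\geq0$. Without vertical saddle connections the vertical flow is minimal, and we have Masur's criterion.

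\begin{theorem}[\cite{Masur:HD}]\label{Thm:Masur}
The vertical foliation of a recurrent translation surface without vertical saddle connections is uniquely ergodic.
\end{theorem}

Write a class $u\in H^1$ as $u=\alpha x+\beta y$, where the functions $\alpha,\beta$ are constant on each triangle. Let $\beta_L(z)$ be the average of $\beta$ over the vertical segment of length $L$ that starts at $z$. By the ergodic theorem, $\beta_L$ converges in $L^1$ to an invariant function $\bar\beta$. For a set $A$ invariant under the vertical flow,
\[
\int_A x\wedge u=\int_A\bar\beta\; x\wedge y
\]
is the value of $u$ on the asymptotic cycle of the transverse measure restricted to $A$. It does not depend on $y$. We say that $u$ has \emph{non-zero flux} if this number is non-zero for some $A$, that is, if $\bar\beta$ is not zero in $L^1$.

\subsection{Curves and subsurfaces}\label{Sec:curves}
A \emph{curve} is the homotopy class of a simple closed curve in $\So$ that bounds no disk or once-punctured disk. Subsurfaces of $\So$ are connected and essential. An \emph{interior curve} of a subsurface $Y$ is a curve in $Y$ that is not homotopic into $\partial Y$. The complexity $\xi(Y)$ is the largest number of distinct, pairwise disjoint interior curves. We write $\xi=\xi(\So)$.

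The length $\ell(\gamma)$ of a curve on $M(x,y)$ is the infimum of $\int|x|+|y|$ over its representatives. It agrees with the Euclidean length up to a factor $\sqrt2$. The length of a finite collection is the sum of the lengths. The completion $\widehat M$ of the universal cover of $\So$ is a CAT(0) space in which $\gamma$ has an axis. Its image is a \emph{flat geodesic} for $\gamma$. This is a closed trajectory or a chain of saddle connections, it is a limit of simple representatives, and it minimizes both $\int|x|$ and $\int|y|$.

Any finite collection of curves has representatives in minimal position whose lengths are arbitrarily close to the infima. (Remove innermost bigons by replacing the longer side with a copy of the shorter one.) We will use two consequences.

\begin{lemma}\label{Lem:surgery}
\begin{enumerate}
\item If a collection $G$ of curves fills a subsurface $Y$, then each boundary curve of $Y$ has length at most $2\ell(G)$, and each interior curve $\gamma$ satisfies $\ell(\gamma)\leq2\ell(G)\I(\gamma,G)$.
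\item If $\xi(Y)\geq1$ and $\gamma$ crosses $\partial Y$, then $Y$ has an interior curve of length at most $2\ell(\gamma)+\ell(\partial Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The components of $Y\setminus G$ are disks, once-punctured disks and collars of $\partial Y$, and the side of each along $G$ has length at most $2\ell(G)$. Each arc of $\gamma\setminus G$ can be pushed into such a side without going around it more than once. This gives (1). For (2), take an arc of $\gamma\cap Y$ and consider the boundary of a neighborhood of its union with $\partial Y$.
\end{proof}

\subsection{Limits of translation surfaces}
We recall the Deligne--Mumford limit in the form that we need; compare \cite{Masur:HD,McMullen}. Let $M_n$ be translation structures on $(\Sigma,Z)$ of bounded area, with holomorphic forms $\zeta_n$. After passing to a subsequence, there are multicurves $\Gamma_n\subset\So$, possibly empty, whose hyperbolic lengths tend to zero, and the components of $\So\setminus\Gamma_n$ form finitely many convergent sequences. For each such sequence $Y_n$, there are a closed Riemann surface $N$, a finite set $P\subset N$, a holomorphic $1$--form $\zeta$ on $N$, and diffeomorphisms
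\[
f_n\colon N\setminus P\to Y_n
\qquad\text{with}\qquad f_n^*\zeta_n\to\zeta
\]
smoothly on compact sets. The form $\zeta$ has no poles because it is square integrable. In this situation we say that $M_n$ \emph{converges}, and we call $Y_n$ \emph{substantial} if $\zeta\neq0$.

If $Y_n$ is substantial, then $N$ has positive genus and, by Hurwitz's theorem, the zeros of $\zeta$ lie in $P$. We then fix $R>0$ so that the flat $2R$--disks about the points of $P$ are disjoint embedded cones. For $r\leq R$, we let $N_r$ be the complement of the open $r$--disks about $P$.

\begin{lemma}\label{Lem:limits}
Suppose that $M_n$ converges.
\begin{enumerate}
\item We have $\ell(\Gamma_n)\to0$. If $Y_n$ is not substantial, then it is a pair of pants or it is filled by a collection of curves whose length tends to zero.
\item If $Y_n$ is substantial, there is $\rho>0$ so that, for large $n$, all its interior curves have length at least $\rho$.
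\item For each $\delta>0$ there is $r>0$ so that, for large $n$, the center of any embedded Euclidean $\delta$--disk in $\So$ lies in $f_n(N_r)$ for a substantial component.
\end{enumerate}
\end{lemma}

\begin{proof}
In a conformal annulus of modulus $\Lambda$, the flat length of a round circle is a convex function of its height. By the Cauchy--Schwarz inequality, the middle circle has flat length at most $\sqrt{\area/\Lambda}$. Hence $\ell(\Gamma_n)\to0$, and every point outside the images of large compact sets lies on a short loop that is non-trivial in $\So$. If $\zeta=0$, then $f_n$ sends any compact family of loops to short loops. This proves (1) and (3). For (2), every representative of an interior curve meets $f_n(N_R)$, and each point of this set is the center of an embedded disk of definite radius.
\end{proof}

\subsection{Absolutely friendly measures}\label{Sec:friendly}
A Radon measure $m$ on $\RR^k$ is \emph{absolutely friendly} \cite{KLW,PV} if there are $D,\kappa>0$ with the following property. For every ball $J$ of radius $r\leq1$ centered in the support of $m$, every affine hyperplane $L$ and every $\ep>0$,
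\begin{equation}\label{Eq:friendly}
m(2J)\leq D\,m(J)
\qquad\text{and}\qquad
m\{s\in J: d(s,L)\leq\ep r\}\leq D\ep^\kappa m(J).
\end{equation}
Lebesgue measure is an example. Hyperplanes are null sets for such a measure, and the density theorem and the weak type maximal inequality hold.

\section{Families of translation surfaces}\label{Sec:families}

All the results of the introduction follow from the next theorem. Let $m$ be an absolutely friendly measure on $\RR^k$ and let $E_0\subset\RR^k$ be a Borel set. Let $x_s\in H^1$ and the linear maps $b_s\colon\RR^k\to H^1$ be Borel functions of $s\in E_0$. We assume that, for each $s\in E_0$,
\begin{equation}\label{Eq:derivative}
x_{s'}-x_s=b_s(s'-s)+o(|s'-s|)\qquad\text{as $s'\to s$ in $E_0$}.
\end{equation}

\begin{theorem}\label{Thm:flat}
The following holds for $m$--almost every $s\in E_0$. Let $M$ be a translation structure on $(\Sigma,Z)$ with real period class $x_s$ and without vertical saddle connections. If some class in the image of $b_s$ has non-zero flux on $M$, then $M$ is recurrent.
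\end{theorem}

We assume from now until the end of Section~\ref{Sec:enlarge} that the theorem is false. There are countably many isotopy classes of triangulations. By Section~\ref{Sec:translation}, we may perturb $y$ into a fixed countable dense set of classes that are injective on $H_1(\Sigma,Z;\ZZ)$. Hence there are one triangulation, one such class $y$, and a Borel set of parameters of positive measure for which $M(x_s,y)$ is a counterexample. These surfaces have no horizontal saddle connections or horizontal closed trajectories. Put
\[
M_{s,t}=M(e^tx_s,e^{-t}y).
\]
By the theorems of Lusin and Egorov, there is a compact set $E$ of such parameters, of positive measure and contained in the support of $m$, with the following properties.
\begin{itemize}
\item[(E1)] The maps $x_s$ and $b_s$ are continuous on $E$, and \eqref{Eq:derivative} holds uniformly for $s,s'\in E$.
\item[(E2)] The length of the shortest saddle connection of $M_{s,t}$ tends to zero as $t\to\infty$, uniformly for $s\in E$.
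\item[(E3)] For each $u\in H^1$, the convergence $\beta_L\to\bar\beta$ in $L^1(M_{s,0})$ is uniform for $s\in E$.
\end{itemize}
For (E3) it is enough to consider the indicator functions of the triangles, since the values of $\beta$ are bounded over $E$.

For a curve $\gamma$, let $h_s(\gamma)$ and $v(\gamma)$ be the infima of $\int|x_s|$ and $\int|y|$ over its representatives. Its length on $M_{s,t}$ is
\[
\ell_{s,t}(\gamma)=e^th_s(\gamma)+e^{-t}v(\gamma).
\]
We have $h_s(\gamma)>0$ because there are no vertical saddle connections, and $v(\gamma)>0$ does not depend on $s$. By (E1) there is $C\geq1$ so that, on every tangent vector and for all $s,s'\in E$,
\begin{equation}\label{Eq:pointwise}
|x_{s'}-x_s|\leq C|s'-s|\,\big(|x_s|+|y|\big).
\end{equation}
Shrinking $E$ so that its diameter is at most $1/C$, we obtain
\begin{equation}\label{Eq:upper}
h_{s'}(\gamma)\leq2h_s(\gamma)+C|s'-s|\,v(\gamma).
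\end{equation}

For a lower bound we need a linear function of the periods. The saddle connections that make up a flat geodesic change with $s$, but the following sum does not.

\begin{lemma}\label{Lem:linear}
For every curve $\gamma$ there is a linear functional $L_\gamma$ on $H^1$ so that, for all $s\in E$ and every flat geodesic $\gamma_s$ for $\gamma$ on $M_{s,0}$,
\[
L_\gamma(u)=\int_{\gamma_s}\operatorname{sign}\big(y(\dot\gamma_s)\big)\,u .
\]
In particular, $|L_\gamma(x_s)|\leq h_s(\gamma)$ for all $s\in E$.
\end{lemma}

\begin{proof}
The space $\widehat M$ and its horizontal foliation do not depend on $s$. The leaf space is a tree, and a primitive of $y$ descends to a height function on this tree. Leaves are convex and the axis $\hat\gamma_s$ has no horizontal segments, so $\hat\gamma_s$ meets each leaf at most once. It therefore projects homeomorphically to the axis of $\gamma$ in the tree.

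The sign of $y$ along $\hat\gamma_s$ changes exactly over the local extrema of the height on this axis. Such a change can occur only at a lift of a point of $Z$, and each leaf contains at most one such lift. So the points of $\widehat M$ where the sign changes do not depend on $s$, and neither do the signs between them. Since $u$ is closed, the integral does not depend on $s$. If the sign never changes, the integral is $\pm u(\gamma)$, with the sign of $y(\gamma)$.
\end{proof}

\section{The shear of a subsurface}\label{Sec:shear}

Throughout this section $s_n\in E$, $t_n\to\infty$, the surfaces $M_n=M_{s_n,t_n}$ converge, and $Y_n$ is a substantial component with limit $(N,P,\zeta)$. In flat coordinates on $N$ we write $\zeta=dz_1+i\,dz_2$.

\begin{lemma}\label{Lem:shear}
After passing to a subsequence, there is a linear functional $c$ on $H^1$ with the following properties, for all $u\in H^1$ and $0<r\leq R$.
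\begin{enumerate}
\item The form $u_n=e^{-t_n}(u-c(u)y)$ is uniformly bounded on $M_n$. Its integrals over paths of bounded length in $f_n(N_r)$ tend to zero uniformly.
\item The function $\bar\beta$ associated to $u$ and $s_n$ satisfies $\int_{f_n(N_r)}|\bar\beta-c(u)|\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to treat a basis of $H^1$. We have
\[
e^{-t_n}u=e^{-2t_n}\alpha\,\operatorname{Re}\zeta_n+\beta\,\operatorname{Im}\zeta_n,
\]
where $\alpha$ and $\beta$ are uniformly bounded. Along a subsequence, the pullbacks of these closed forms converge weakly on $N\setminus P$ to a closed form $\beta_\infty\,dz_2$. Thus $\partial\beta_\infty/\partial z_1=0$ as a distribution.

Let $\psi$ be a smooth function with compact support in $N\setminus P$. The functions $\psi_n=\psi\circ f_n^{-1}$ are uniformly Lipschitz on $M_n$. For fixed $L$, the function $\beta_L$ is an average over segments whose length on $M_n$ is $Le^{-t_n}$, so
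\[
\int(\beta-\beta_L)\psi_n=O(Le^{-t_n}).
\]
By (E3) it follows that $\int(\beta-\bar\beta)\psi_n\to0$. So $\beta_\infty$ is also the weak limit of $\bar\beta\circ f_n$. Since $\bar\beta$ is invariant under the vertical flow, $\partial\beta_\infty/\partial z_2=0$. As $N\setminus P$ is connected, $\beta_\infty$ is a constant $c(u)$.

The local primitives of $f_n^*u_n$ are uniformly Lipschitz and their differentials tend to zero weakly. Hence their oscillations tend to zero locally uniformly, which is (1). In particular, if $\delta$ is small compared to $r$ and $L=\delta e^{t_n}$, then $\beta_L\to c(u)$ uniformly on $f_n(N_r)$. Now (2) follows from (E3).
\end{proof}

We call $c$ the \emph{shear} of $Y_n$. We want to apply it to interior curves of $Y_n$ that may be arbitrarily long. For this we show that they spend little of their length outside $f_n(N_r)$.

\begin{lemma}\label{Lem:arcs}
There is $\Theta>0$ so that the following holds for each $r\leq R/4$ and all large $n$. A flat geodesic for an interior curve of $Y_n$ is either a closed trajectory in $f_n(N_r)$, or alternates between
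\begin{itemize}
\item straight segments in $f_n(N_r)$ of Euclidean length at least $R/2$, and
\item arcs of Euclidean length at most $\Theta r$, each homotopic relative to its endpoints to an arc of $\partial f_n(N_r)$ of length at most $\Theta r$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Theta$ be twice the largest cone angle of $N$, and let $\calH$ be the closure of $\Sigma\setminus f_n(N_r)$. It contains $Z$. By smooth convergence, for large $n$ the boundary circles of $\calH$ are strictly convex and have length at most $\Theta r$. Also, the square of the distance to $P$, transported by $f_n$, is strictly convex along straight lines in the region where this distance is between $r$ and $R$. So a straight segment that leaves $\calH$ travels at least $R/2$ before it returns.

The components of the preimage of $\calH$ in $\widehat M$ are closed and locally convex, hence convex. An axis of $\gamma$ therefore meets each of them in a connected set. Consider the tree dual to the preimage of $\partial\calH$. Since $\gamma$ is an interior curve, its deck transformation fixes a vertex $o$ that corresponds to a lift of $f_n(N_r)$, and fixes no edge. The axis gives an invariant path in this tree, which must pass through $o$ infinitely often in both directions. The path cannot come back to a neighbor of $o$ after leaving it, so it never goes beyond the neighbors of $o$.

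Thus every arc of the geodesic in $\calH$ is homotopic into $\partial\calH$. It is a limit of simple arcs, so it is homotopic to an arc that goes around a boundary circle at most once. Being geodesic, it is no longer than this arc.
\end{proof}

\begin{proposition}\label{Prop:speed}
Let $\gamma_n$ be interior curves of $Y_n$ with $\ell_{s_n,t_n}(\gamma_n)=O\big(e^{-t_n}v(\gamma_n)\big)$. Then
\[
\frac{L_{\gamma_n}}{v(\gamma_n)}\to c .
\]
\end{proposition}

\begin{proof}
Fix $u\in H^1$ and put $\ell_n=\ell_{s_n,t_n}(\gamma_n)$. By Lemma~\ref{Lem:linear}, the number
\[
e^{-t_n}\big(L_{\gamma_n}(u)-c(u)v(\gamma_n)\big)
\]
is the integral of $\pm u_n$ along a flat geodesic on $M_n$, and the sign is constant on each straight segment. Fix $r$ and use Lemma~\ref{Lem:arcs}. The parts in $f_n(N_r)$ can be divided into $O(\ell_n)$ straight pieces of bounded length; for a closed trajectory we use here that $\ell_n\geq\rho$. By Lemma~\ref{Lem:shear}(1) they contribute $o(\ell_n)$. There are at most $2\ell_n/R$ other arcs, and each contributes $O(r)$, with a constant that does not depend on $r$. Since $r$ is arbitrary, the integral is $o(\ell_n)=o(e^{-t_n}v(\gamma_n))$.
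\end{proof}

\begin{definition}\label{Def:sheared}
A \emph{sheared sequence} is a sequence $(s_n,t_n,Y_n)$ as above, with shear $c$ and with $s_n\to s_*\in E$, such that
\begin{enumerate}
\item the linear functional $\phi=c\circ b_{s_*}$ on $\RR^k$ is not zero, and
\item $m\big(B(s_n,e^{-2t_n})\setminus E\big)=o\big(m(B(s_n,e^{-2t_n}))\big)$.
\end{enumerate}
Its \emph{complexity} is $\xi(Y_n)$, which does not depend on $n$.
\end{definition}

\begin{lemma}\label{Lem:start}
There exists a sheared sequence.
\end{lemma}

\begin{proof}
Let $s_n=s_*$ be a density point of $E$, so that (2) holds for any $t_n\to\infty$. Choose $u$ in the image of $b_{s_*}$ with non-zero flux. For some $\ep>0$, the set $A=\{|\bar\beta|\geq\ep\}$ has positive area.

The first return map to a horizontal segment of length $1/n$ divides $M_{s_*,0}$ into a bounded number of rectangles, whose interiors are embedded in $\So$. One of them meets $A$ in a set of area bounded below. Let $e^{-t_n}\leq1/n$ be its width. On $M_{s_*,t_n}$ this rectangle has width one, and its height is bounded above and below. After we remove a thin border of fixed width, it still meets $A$ in a set of area bounded below. Pass to a convergent subsequence. By Lemma~\ref{Lem:limits}(3), the smaller rectangle lies in $f_n(N_r)$ for a substantial component $Y_n$. Then Lemma~\ref{Lem:shear}(2) gives $|c(u)|\geq\ep$.
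\end{proof}

\section{Short curves in a sheared subsurface}\label{Sec:short}

Fix a sheared sequence $(s_n,t_n,Y_n)$ with $Y_n\neq\So$. We now vary the parameter near $s_n$ and follow $Y_n$ forward in time.

\begin{lemma}\label{Lem:large}
There are $0<\delta\leq1/2$ and $0<\ep_0\leq1$ with the following properties. Put $I_n=B(s_n,\delta e^{-2t_n})$. For large $n$ and $s\in E\cap I_n$,
\begin{enumerate}
\item the length functions $\ell_{s,t_n}$ and $\ell_{s_n,t_n}$ differ by a factor of at most $2$;
\item every collection $G$ of curves that fills $Y_n$ has $\ell_{s,t}(G)>\ep_0$ for all $t\in\RR$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{Eq:upper} when $C\delta\leq1$.

By Masur \cite{Masur:CT}, the surface $N$ contains a closed flat cylinder, which we may take to be disjoint from $P$. By \eqref{Eq:pointwise}, the holomorphic form of $M_{s,t_n}$ differs from $\zeta_n$ by at most $2C\delta$ in the metric of $M_n$. So for $\delta$ small and $n$ large, the developing map of $M_{s,t_n}$ composed with $f_n$ has derivative uniformly close to the identity on the strip covering the cylinder. It is then injective, and its image contains a straight strip of half the width that is parallel to the holonomy. Hence $M_{s,t_n}$ contains a flat cylinder of area at least a fixed $A_0>0$, whose core $\gamma$ is an interior curve of $Y_n$.

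This cylinder has the same area on $M_{s,t}$. If $w$ is its circumference there, then $\ell_{s,t}(G)\geq\I(\gamma,G)A_0/w$. By Lemma~\ref{Lem:surgery}(1), we also have $w\leq2\ell_{s,t}(G)\I(\gamma,G)$. So $\ell_{s,t}(G)^2\geq A_0/2$.
\end{proof}

Let $\eta>0$ be a constant, to be chosen in Proposition~\ref{Prop:thick}. For $s\in E\cap I_n$, define the \emph{waiting time} $t(s)$ by
\[
e^{t(s)}h_s(\partial Y_n)=\eta,
\]
and write $\ell_s=\ell_{s,t(s)}$. By Lemmas~\ref{Lem:limits}(1) and \ref{Lem:large}(1), we have $\ell_{s,t_n}(\partial Y_n)\to0$. Therefore, uniformly in $s$,
\begin{equation}\label{Eq:wait}
t(s)-t_n\to\infty,\qquad v(\partial Y_n)=o(e^{t_n}),\qquad \ell_s(\partial Y_n)\to\eta .
\end{equation}

\begin{lemma}\label{Lem:transverse}
Let $n$ be large, let $s,s'\in E\cap I_n$, and let $\gamma$ be an interior curve of $Y_n$ with $\ell_s(\gamma)\leq1$. Then $v(\gamma)\geq\rho e^{t_n}/3$ and
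\[
h_s(\gamma)+h_{s'}(\gamma)\geq v(\gamma)\Big(|\phi(s-s')|-o(|s-s'|)\Big).
\]
\end{lemma}

\begin{proof}
We have $e^{t_n}h_s(\gamma)\leq e^{t_n-t(s)}\to0$, while $\ell_{s,t_n}(\gamma)\geq\rho/2$. This gives the first claim, and shows that $\ell_{s_n,t_n}(\gamma)\leq4e^{-t_n}v(\gamma)$. By Proposition~\ref{Prop:speed}, $L_\gamma/v(\gamma)\to c$ uniformly over such curves. By (E1), $x_s-x_{s'}=b_{s_*}(s-s')+o(|s-s'|)$. Finally, Lemma~\ref{Lem:linear} gives $h_s(\gamma)+h_{s'}(\gamma)\geq|L_\gamma(x_s-x_{s'})|$.
\end{proof}

Let $0<\ep\leq1$ and $K\geq12$. An interior curve $\gamma$ of $Y_n$ is \emph{$(\ep,K)$--isolated} at $s\in E\cap I_n$ if $\ell_s(\gamma)\leq\ep$, and every interior curve $\gamma'$ that crosses $\gamma$ has $\ell_s(\gamma')>K\ep$. Let $\calB_\gamma$ be the set of such $s$, and let $\calB(\ep,K)$ be the union of the sets $\calB_\gamma$.

\begin{lemma}\label{Lem:isolated}
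There is a constant $C_1$, which does not depend on $\ep$, $K$ or $\eta$, so that for all large $n$
\[
m\big(\calB(\ep,K)\big)\leq C_1K^{-\kappa}m(I_n).
\]
\end{lemma}

\begin{proof}
Put $\theta=1/(12C)$. To $\gamma$ and $s\in\calB_\gamma$ we associate
\[
r=\frac{\ep e^{-t(s)}}{v(\gamma)}=\frac{\ep\,h_s(\partial Y_n)}{\eta\,v(\gamma)}
\qquad\text{and}\qquad J=B(s,\theta Kr).
\]
By \eqref{Eq:wait} and Lemma~\ref{Lem:transverse},
\[
r=o(e^{-2t_n})\qquad\text{and}\qquad r\,v(\partial Y_n)=o\big(h_s(\partial Y_n)\big).
\]
The first estimate gives $J\subset2I_n$. The second, together with \eqref{Eq:upper} applied to $\partial Y_n$ in both directions, shows that the waiting time is nearly constant near $s$:
\begin{equation}\label{Eq:constant}
|t(s')-t(s)|\leq\log3\qquad\text{for } s'\in E\cap I_n\cap5J .
\end{equation}

Suppose that $s'\in\calB_\gamma\cap5J$. Then $h_s(\gamma)\leq rv(\gamma)$ and $h_{s'}(\gamma)\leq3rv(\gamma)$. By Lemma~\ref{Lem:transverse}, $|\phi(s-s')|\leq4r+o(r)\leq5r$. So $\calB_\gamma\cap5J$ lies within $5r/|\phi|$ of a hyperplane, and \eqref{Eq:friendly} gives
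\begin{equation}\label{Eq:slab}
m(\calB_\gamma\cap5J)\leq D^4\big(\theta K|\phi|\big)^{-\kappa}m(J).
\end{equation}

For each $\gamma$, use the Vitali covering lemma to choose pairwise disjoint balls $J$ of this form so that the balls $5J$ cover $\calB_\gamma$. We claim that a point lies in at most $\xi$ of all the chosen balls. Suppose that the balls associated to $(\gamma,s)$ and $(\gamma',s')$ meet, with $r\leq r'$. Then $|s-s'|\leq2\theta Kr'$. By \eqref{Eq:upper} and \eqref{Eq:constant},
\begin{align*}
\ell_s(\gamma')&\leq3e^{t(s')}\big(2h_{s'}(\gamma')+2C\theta Kr'v(\gamma')\big)+3e^{-t(s')}v(\gamma')\\
&\leq6\ep+6C\theta K\ep\leq K\ep .
\end{align*}
Since $\gamma$ is isolated at $s$, it does not cross $\gamma'$. So the chosen balls through a point belong to distinct, pairwise disjoint curves, which proves the claim. Hence the measures of the chosen balls sum to at most $\xi\,m(2I_n)\leq\xi D\,m(I_n)$. The lemma follows by summing \eqref{Eq:slab}.
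\end{proof}

\begin{proposition}\label{Prop:thick}
There is $\eta>0$ so that the following holds for large $n$. For all $s\in E\cap I_n$ outside a set of measure at most $m(I_n)/2$, every interior curve $\gamma$ of $Y_n$ has $\ell_s(\gamma)>2\eta$.
\end{proposition}

\begin{proof}
Choose $K\geq12$ with $\xi C_1K^{-\kappa}\leq1/2$. For $1\leq j\leq\xi+1$ put
\[
\ep_j=(2K+1)^{j-\xi-1}\ep_0,
\]
and let $\eta=\ep_1/2$. By Lemma~\ref{Lem:isolated}, the union of the sets $\calB(2\ep_j,K)$ for $j\leq\xi$ has measure at most $m(I_n)/2$. Let $s\in E\cap I_n$ lie outside this union, and suppose that some interior curve has $\ell_s$--length at most $\ep_1$. Let $G_1$ consist of this curve.

Assume inductively that $G_j$ is a collection of interior curves with $\ell_s(G_j)\leq\ep_j$, which fills a subsurface $W_j\subset Y_n$ with $\xi(W_j)\geq j-1$. By Lemma~\ref{Lem:large}(2), $W_j\neq Y_n$. In particular $j\leq\xi$, and some boundary curve $\gamma$ of $W_j$ is an interior curve of $Y_n$. By Lemma~\ref{Lem:surgery}(1), $\ell_s(\gamma)\leq2\ep_j$. As $\gamma$ is not $(2\ep_j,K)$--isolated, it is crossed by an interior curve of length at most $2K\ep_j$. Add this curve to $G_j$ to obtain $G_{j+1}$. Then $\ell_s(G_{j+1})\leq\ep_{j+1}$, and $\gamma$ is an interior curve of $W_{j+1}$, so $\xi(W_{j+1})\geq j$. The induction thus continues to $j=\xi+1$, which is a contradiction.
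\end{proof}

\section{Enlarging the subsurface}\label{Sec:enlarge}

\begin{proposition}\label{Prop:enlarge}
If $(s_n,t_n,Y_n)$ is a sheared sequence with $Y_n\neq\So$, then there is a sheared sequence of larger complexity.
\end{proposition}

\begin{proof}
We keep the notation of Section~\ref{Sec:short}.

\subsection*{Step 1: The new parameters}
By Definition~\ref{Def:sheared}(2) and \eqref{Eq:friendly}, the set $B(s_n,e^{-2t_n})\setminus E$ has measure $o(m(I_n))$. By the maximal inequality, there are $\delta_n\to0$ such that all $s\in E\cap I_n$, outside a set of measure $o(m(I_n))$, satisfy
\[
m\big(B(s,r)\setminus E\big)\leq\delta_n\,m\big(B(s,r)\big)\qquad\text{for all } r\leq\delta e^{-2t_n}.
\]
So we can choose $s_n'\in E\cap I_n$ that satisfies both this inequality and the conclusion of Proposition~\ref{Prop:thick}. Put $t_n'=t(s_n')$ and $M_n'=M_{s_n',t_n'}$. Then $s_n'\to s_*$, and by \eqref{Eq:wait} the pairs $(s_n',t_n')$ satisfy Definition~\ref{Def:sheared}(2). Pass to a subsequence so that $M_n'$ converges, with multicurves $\Gamma_n'$.

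\subsection*{Step 2: The new subsurface}
On $M_n'$, the interior curves of $Y_n$ are longer than $2\eta$, and the length of $\partial Y_n$ tends to $\eta$. By Lemma~\ref{Lem:surgery}(2), a curve of length less than $\eta/4$ can neither cross $\partial Y_n$ nor be an interior curve of $Y_n$. Applying this to $\Gamma_n'$, we see that $Y_n$ is isotopic into a component $Y_n'$ of $\So\setminus\Gamma_n'$. This component is not a pair of pants and is not filled by short curves, so it is substantial by Lemma~\ref{Lem:limits}(1). Denote its limit by $(N',P',\zeta')$, its maps by $f_n'$ and its shear by $c'$.

Some boundary curve of $Y_n$ has length bounded below on $M_n'$. It does not belong to $\Gamma_n'$, so it is an interior curve of $Y_n'$. Therefore $\xi(Y_n')>\xi(Y_n)$.

\subsection*{Step 3: The shear is unchanged}
The boundary curves of $Y_n$ have bounded length on $M_n'$. By Lemma~\ref{Lem:arcs}, those that are interior to $Y_n'$ are the images of curves of bounded length in the compact surface $N_r'$, and there are finitely many of these. So, along a subsequence, $Y_n$ is isotopic to $f_n'(W)$ for a fixed subsurface $W\subset N'\setminus P'$. Let $G$ be a finite collection of interior curves that fills $W$. Then $G_n=f_n'(G)$ fills $Y_n$ and has bounded length on $M_n'$.

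If $e^{-t_n'}v(G_n)$ tended to zero along a subsequence, then for a large fixed $T$ we would have $\ell_{s_n',t_n'-T}(G_n)<\ep_0$. This contradicts Lemma~\ref{Lem:large}(2). So there are $\gamma_n\in G_n$ with $e^{-t_n'}v(\gamma_n)$ bounded below, and hence
\[
\ell_{s_n',t_n'}(\gamma_n)=O\big(e^{-t_n'}v(\gamma_n)\big).
\]
Since $t_n\leq t_n'$, Lemma~\ref{Lem:large}(1) then gives
\[
\ell_{s_n,t_n}(\gamma_n)\leq2\ell_{s_n',t_n}(\gamma_n)=O\big(e^{-t_n}v(\gamma_n)\big).
\]
The curve $\gamma_n$ is interior to both $Y_n$ and $Y_n'$, and the functional $L_{\gamma_n}/v(\gamma_n)$ depends on neither the parameter nor the time. By Proposition~\ref{Prop:speed}, it converges both to $c$ and to $c'$. Thus $c'\circ b_{s_*}=\phi\neq0$, and $(s_n',t_n',Y_n')$ is a sheared sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:flat}]
By Lemma~\ref{Lem:start} and Proposition~\ref{Prop:enlarge}, there is a sheared sequence with $Y_n=\So$. By Lemma~\ref{Lem:limits}(2), the lengths of all curves on $M_{s_n,t_n}$ are bounded below. On the other hand, by (E2) these surfaces have saddle connections whose lengths tend to zero. Since $\Sigma$ has positive genus, the boundary of a small neighborhood of a saddle connection contains a curve. This contradiction proves the theorem.
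\end{proof}

\section{Laminations and interval exchanges}

Theorem~\ref{Thm:main} is the case of Lebesgue measure on $\RR$ in the following statement.

\begin{theorem}\label{Thm:general}
Let $m$ be an absolutely friendly measure on $\RR^k$. Let $s\mapsto\lambda_s$ be a map from an open subset of $\RR^k$ to $V(\tau)$ that is differentiable $m$--almost everywhere. For $m$--almost every $s$, if $\nu$ is an ergodic component of $\lambda_s$ and $\omega(\nu,\cdot)$ is not zero on the image of $d\lambda_s$, then the support of $\nu$ is uniquely ergodic.
\end{theorem}

\begin{proof}
We work on a Borel set of full measure on which the map is differentiable. Represent $\lambda_s$ by a union of foliated rectangles, one for each branch of positive weight. Cut it along the finitely many leaf segments that join two cusps. This gives a recurrent track $\tau'$ carried by $\tau$, whose components correspond to the minimal components of $\lambda_s$. Let $\sigma$ be the component that carries $\nu$. We may assume that $\sigma$ is not a closed curve. There are countably many pairs $(\tau',\sigma)$, so we may fix one.

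Consider the set of $s$ for which $\lambda_s$ lies in the subspace $W(\tau')\subset W(\tau)$, and let $E_0$ consist of its points of density. For $s\in E_0$, the image of $d\lambda_s$ lies in $W(\tau')$. Otherwise the part of the set in $B(s,r)$ would lie within $o(r)$ of a hyperplane as $r\to0$, contrary to \eqref{Eq:friendly}.

Let $\hat\sigma$ be a component of the orientation cover of $\sigma$. Collapse each boundary component of its neighborhood to a point. We obtain a closed surface $\Sigma$ with a finite set $Z$, and $\hat\sigma\subset\So$. A weight on $\tau'$ restricts to $\sigma$ and lifts to a cycle on $\hat\sigma$. This defines a linear map
\[
\Psi\colon W(\tau')\to H_1(\So;\RR)\cong H^1 .
\]
Put $x_s=\Psi(\lambda_s)$ and $b_s=\Psi\circ d\lambda_s$ for $s\in E_0$. These satisfy \eqref{Eq:derivative}.

Now let $s\in E_0$ lie outside the exceptional set of Theorem~\ref{Thm:flat}, and let $\nu$ be as in the statement, with associated pair $(\tau',\sigma)$. The lifted rectangles give an oriented measured foliation of $\Sigma$ with class $x_s$, with singularities in $Z$ and without saddle connections. It is therefore minimal, and it is the vertical foliation of a translation structure \cite{Masur:IET,Veech}. The lift of $\nu$ is the restriction of the transverse measure to an invariant set, and its asymptotic cycle is the cycle on $\hat\sigma$ given by its weights. Distinct components of $\tau'$ are orthogonal for $\omega$. So, by Section~\ref{Sec:tracks}, the value of $\Psi(w)$ on this cycle is a fixed non-zero multiple of $\omega(\nu,w)$ for all $w\in W(\tau')$.

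Hence some class in the image of $b_s$ has non-zero flux. By Theorems~\ref{Thm:flat} and \ref{Thm:Masur}, the lifted foliation is uniquely ergodic, and so is the support of $\nu$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:manifold}]
Parametrize the submanifold locally by a $C^2$ immersion $s\mapsto\lambda_s$ of an open subset of $\RR^k$ into the weights with sum one. Suppose that $\lambda_s$ is filling and not uniquely ergodic on a set of positive measure. By Theorem~\ref{Thm:general}, the $C^1$ functions $\theta_j=\omega(\lambda_s,\partial_j\lambda_s)$ vanish almost everywhere on this set. At a density point their gradients vanish as well, so
\[
2\omega(\partial_i\lambda_s,\partial_j\lambda_s)=\partial_i\theta_j-\partial_j\theta_i=0 .
\]
Thus $\lambda_s$ and its partial derivatives span an isotropic subspace of dimension $k+1$. It follows that $k\leq\xi(S)-1$.
\end{proof}

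\begin{proof}[Proof of Theorems~\ref{Thm:Mahler} and \ref{Thm:fractal}]
The suspension construction of \cite{Masur:IET,Veech} associates to $\pi$ a pair $(\Sigma,Z)$ and an identification of $H^1(\Sigma,Z;\ZZ)$ with $\ZZ^d$, under which $\int_\Sigma a\wedge b=\pm Q_\pi(a,b)$. For every $a\in\RR^d_+$ it gives a translation structure with real period class $a$, whose vertical flow has $T_{\pi,a}$ as a first return map. If the entries of $a$ are rationally independent, there are no vertical saddle connections. If $Q_\pi(a,b)\neq0$, then $b$ has non-zero flux.

In Theorem~\ref{Thm:Mahler}, both conditions hold for $a(s)$ and $b=\dot a(s)$ outside a countable set of parameters. So Theorems~\ref{Thm:flat} and \ref{Thm:Masur} give the first statement. The curve $a(s)=(s,\ldots,s^d)$ lies in no hyperplane, and for $s>0$
\[
Q_\pi\big(a(s),\dot a(s)\big)=\sum_{i<j,\ \pi(i)>\pi(j)}(j-i)\,s^{i+j-1}>0 .
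\]
This gives the second statement.

For Theorem~\ref{Thm:fractal}, apply Theorem~\ref{Thm:flat} to the identity map of $\RR^d_+$. The union of the rational hyperplanes is a null set for $m$. For $a\in\RR_+^d$, the vector $b=(a_1,2a_2,\ldots,da_d)$ satisfies $Q_\pi(a,b)>0$, so it has non-zero flux. Theorem~\ref{Thm:Masur} now finishes the proof.
\end{proof}

\begin{thebibliography}{BLMR20}

\bibitem[BLMR20]{BLMR} J.~Brock, C.~Leininger, B.~Modami and K.~Rafi, \emph{Limit sets of Teichm\"uller geodesics with minimal nonuniquely ergodic vertical foliation, II}, J. Reine Angew. Math. \textbf{758} (2020).

\bibitem[CM20]{CM} J.~Chaika and H.~Masur, \emph{The set of non-uniquely ergodic $d$-IETs has Hausdorff codimension $1/2$}, Invent. Math. \textbf{222} (2020).

\bibitem[CMW19]{CMW} J.~Chaika, H.~Masur and M.~Wolf, \emph{Limits in $\mathcal{PMF}$ of Teichm\"uller geodesics}, J. Reine Angew. Math. \textbf{747} (2019).

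\bibitem[CSW]{CSW} J.~Chaika, J.~Smillie and B.~Weiss, \emph{Tremors and horocycle dynamics on the moduli space of translation surfaces}, arXiv preprint (2020).

\bibitem[Fr21]{Fraczek} K.~Fr\k{a}czek, \emph{Recurrence for smooth curves in the moduli space and an application to the billiard flow on nibbled ellipses}, Anal. PDE \textbf{14} (2021).

\bibitem[Gab09]{Gabai} D.~Gabai, \emph{Almost filling laminations and the connectivity of ending lamination space}, Geom. Topol. \textbf{13} (2009).

\bibitem[Kea77]{Keane} M.~Keane, \emph{Non-ergodic interval exchange transformations}, Israel J. Math. \textbf{26} (1977).

\bibitem[KMS86]{KMS} S.~Kerckhoff, H.~Masur and J.~Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. \textbf{124} (1986).

\bibitem[KLW04]{KLW} D.~Kleinbock, E.~Lindenstrauss and B.~Weiss, \emph{On fractal measures and Diophantine approximation}, Selecta Math. \textbf{10} (2004).

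\bibitem[LLR18]{LLR} C.~Leininger, A.~Lenzhen and K.~Rafi, \emph{Limit sets of Teichm\"uller geodesics with minimal non-uniquely ergodic vertical foliation}, J. Reine Angew. Math. \textbf{737} (2018).

\bibitem[Mas82a]{Masur:IET} H.~Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. \textbf{115} (1982).

\bibitem[Mas82b]{Masur:TB} H.~Masur, \emph{Two boundaries of Teichm\"uller space}, Duke Math. J. \textbf{49} (1982).

\bibitem[Mas86]{Masur:CT} H.~Masur, \emph{Closed trajectories for quadratic differentials with an application to billiards}, Duke Math. J. \textbf{53} (1986).

\bibitem[Mas92]{Masur:HD} H.~Masur, \emph{Hausdorff dimension of the set of nonergodic foliations of a quadratic differential}, Duke Math. J. \textbf{66} (1992).

\bibitem[MS91]{MS} H.~Masur and J.~Smillie, \emph{Hausdorff dimension of sets of nonergodic measured foliations}, Ann. of Math. \textbf{134} (1991).

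\bibitem[McM13]{McMullen} C.~McMullen, \emph{Diophantine and ergodic foliations on surfaces}, J. Topol. \textbf{6} (2013).

\bibitem[MW02]{MW:ND} Y.~Minsky and B.~Weiss, \emph{Nondivergence of horocyclic flows on moduli space}, J. Reine Angew. Math. \textbf{552} (2002).

\bibitem[MW14]{MW} Y.~Minsky and B.~Weiss, \emph{Cohomology classes represented by measured foliations, and Mahler's question for interval exchanges}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014).

\bibitem[PH92]{PH} R.~Penner and J.~Harer, \emph{Combinatorics of train tracks}, Ann. of Math. Studies 125, Princeton University Press, 1992.

\bibitem[PV05]{PV} A.~Pollington and S.~Velani, \emph{Metric Diophantine approximation and ``absolutely friendly'' measures}, Selecta Math. \textbf{11} (2005).

\bibitem[Vee82]{Veech} W.~Veech, \emph{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. \textbf{115} (1982).

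\bibitem[Vee99]{Veech:M} W.~Veech, \emph{Measures supported on the set of uniquely ergodic directions of an arbitrary holomorphic $1$-form}, Ergodic Theory Dynam. Systems \textbf{19} (1999).

\bibitem[Wei02]{Weiss} B.~Weiss, \emph{Dynamics on parameter spaces: submanifold and fractal subset questions}, in Rigidity in dynamics and geometry, Springer, 2002.

\end{thebibliography}

\end{document}
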